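\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\G}{\mathcal G}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Var}{\mathop{\rm Var}}

\begin{document}

\title{On the second term in the entropy of random walks on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The entropy $H(\mu^n)$ of a random walk on a countable group equals $nh+o(n)$, where $h$ is the Avez entropy. We study the remainder. For every transient, generating measure of finite entropy on any countable group, we prove that $H(\mu^n)-nh-\frac12\log n$ converges in $(-\infty,+\infty]$, and we give a formula for the limit. If the group is acylindrically hyperbolic and $\log\mu\in{\mathbb L}^2(\mu)$, the limit is finite, so that $H(\mu^n)=nh+\frac12\log n+c_\mu+o(1)$. This covers non-elementary hyperbolic groups, mapping class groups and ${\rm Out}(F_k)$, with no symmetry assumption and no moment assumption on the length of the steps. If only $\log\mu\in{\mathbb L}^p(\mu)$ with $1\le p\le 2$, the remainder is at most $p^{-1}\log n+O(1)$, and the coefficient $p^{-1}$ is attained on every such group. We also obtain a local limit theorem along typical trajectories.
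\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure of finite Shannon entropy $H(\mu)$ on a countable group $G$, and let $\mu^n$ be its $n$-th convolution power. The limit $h=\lim_n H(\mu^n)/n$ was introduced by Avez \cite{Av}. The purpose of this paper is to find the asymptotic behavior of the remainder
\begin{equation}\label{defDelta}
\Delta_n=H(\mu^n)-nh\,.
\end{equation}

We begin with an example where everything can be computed. Let $(X_n)$ be the simple random walk on a free group of rank $k\ge2$, and let $q=2k-1$. Given its length $|X_n|=j\ge1$, the element $X_n$ is uniform on a sphere with $(q+1)q^{j-1}$ points. Away from $0$, the length is a biased walk on the integers, and its entropy is given by the classical local limit theorem. One finds $h=\frac{q-1}{q+1}\log q$ and
\begin{equation}\label{free}
H(\mu^n)=nh+\frac12\log n+\frac12\log\frac{2\pi\e}{q}+\frac{2q\log q}{q^2-1}+o(1)\,.
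\end{equation}

This computation depends on radial symmetry. For finitely supported measures on free groups, precise estimates of $\mu^n(x)$ are still available through the saddlepoint approximations of Lalley \cite{La}, but they rely on the algebraic nature of the Green function. On more general groups, the known results concern other aspects of the entropy. Blach\`ere-Ha\"issinsky-Mathieu \cite{BHM} proved that $h$ is the speed of the walk in the Green metric. Gou\"ezel \cite{Go17} proved that $h$ is analytic in $\mu$ among generating measures with a given finite support in a hyperbolic group. Mathieu-Sisto \cite{MS} obtained deviation inequalities and central limit theorems on acylindrically hyperbolic groups, under tail assumptions on the length of the steps. To our knowledge, the asymptotic behavior of \eqref{defDelta} has not been determined in the literature, even for the simple random walk on a surface group.

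The problem has a meaning in boundary theory. By Derriennic \cite{De} and Kaimanovich-Vershik \cite{KV}, $\Delta_n$ is the conditional entropy of $X_n$ given the Poisson boundary. Kaimanovich \cite{Ka} showed that a geometric boundary is the Poisson boundary exactly when the corresponding conditional entropy is $o(n)$, and he checked this on hyperbolic groups under a logarithmic moment. Chawla-Forghani-Frisch-Tiozzo \cite{CFFT} removed the moment assumption and treated acylindrically hyperbolic groups. Their argument reveals a small positive proportion of the increments, and its conclusion is the bound $o(n)$.

One may therefore ask whether an expansion such as \eqref{free} holds on all these groups, and what can be said under finite entropy alone. We answer both questions, by means of two results of a different nature.

Theorem \ref{T1} involves no geometry. It says that $\Delta_n-\frac12\log n$ has a limit, possibly $+\infty$, for every transient generating walk of finite entropy. The term $\frac12\log n$ is the entropy of the \emph{time} given the position. To see this, we run the walk during blocks of random duration and condition on the displacement in each block. The durations then become independent, and their sum is approximately Gaussian.

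Theorem \ref{T2} gives the upper bound on acylindrically hyperbolic groups. Since the steps may be arbitrarily long, we do not locate the walk on its limit geodesic by its distance from the origin. We use instead the logarithm of the probability of a shadow, which is controlled by the entropy. Examples will show that the integrability conditions in Theorem \ref{T2} are of the right order.

\smallskip

We write $u_n\ll v_n$ when $u_n\le Cv_n$ for a constant $C$ independent of $n$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\section{Main results}\label{Sec2}

Let $G$ be a countable group with identity $\id$. We always assume that $\mu$ is \emph{generating}, that is, its support generates $G$ as a semigroup. Let $(g_i)_{i\ge1}$ be iid with law $\mu$, and let $X_0=\id$ and $X_n=g_1\cdots g_n$. The period and the Green function are
\[
d=\gcd\{n\ge1:\mu^n(\id)>0\}\quad\text{and}\quad \G(x)=\sum_{n\ge0}\mu^n(x)\,.
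\]
For each $x$, the integers $n$ with $\mu^n(x)>0$ lie in a single class modulo $d$. The walk is transient if $\G(\id)<\infty$.

We call \emph{clock} an integrable random variable $N$ with values in $\{0,1,2,\dots\}$ which is independent of $(g_i)_{i\ge1}$. Let $U_w$ denote a clock uniformly distributed on $\{0,\dots,w-1\}$. Define
\begin{equation}\label{defsigma}
\sigma^2=\sup\Big\{\frac{\E\big(\Var(N\,|\,X_N)\big)}{\E (N)}\ :\ N\text{ is a bounded clock and }\E (N)>0\Big\}\,.
\end{equation}

\begin{Theorem}\label{T1}
Let $\mu$ be a generating measure of finite entropy on a countable group, and assume that the walk is transient. Then $\sigma^2>0$, and the limit
\[
c_\mu=\lim_{n\to\infty}\Big(H(\mu^n)-nh-\frac12\log n\Big)
\]
exists in $(-\infty,+\infty]$. If $\sigma^2=\infty$, then $c_\mu=+\infty$. If $\sigma^2<\infty$, then
\[
\alpha=\lim_{k\to\infty}\big(H(X_{U_{2^k}})-h\,\E (U_{2^k})-k\log2\big)
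\]
exists in $(-\infty,+\infty]$, and
\[
c_\mu=\alpha+\frac12\log\frac{2\pi\e\,\sigma^2}{d^2}\,.
\]
\end{Theorem}

The value $+\infty$ occurs, for instance for the simple random walk on ${\mathbb Z}^3$. Our second result shows that the limit is finite on a large class of groups.

An isometric action of $G$ on a metric space $({\mathcal X},\rho)$ is \emph{acylindrical} if, for every $\varepsilon>0$, there are $R_0$ and $m_0$ such that, whenever $\rho(u,v)\ge R_0$,
\begin{equation}\label{acyl}
\#\{g\in G:\ \rho(u,gu)\le\varepsilon\text{ and }\rho(v,gv)\le\varepsilon\}\le m_0\,.
\end{equation}
Following Osin \cite{Os}, $G$ is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a geodesic Gromov hyperbolic space. Such a group contains a free group of rank two. It is thus non-amenable, so that a generating walk of finite entropy is transient and has $h>0$ (see \cite{KV}). For $p\ge1$, consider the condition
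\begin{equation}\label{Mp}
\sum_{g\in G}\mu(g)\,|\log\mu(g)|^p<\infty\,.
\end{equation}
For $p=1$, it means that $\mu$ has finite entropy.

\begin{Theorem}\label{T2}
Let $G$ be a countable acylindrically hyperbolic group, and let $\mu$ be a generating measure satisfying \eqref{Mp} for some $p\in[1,2]$. Then there is a constant $C$ such that, for all $n\ge1$,
\begin{equation}\label{twosided}
\frac12\log n-C\le H(\mu^n)-nh\le\frac1p\log n+C\,.
\end{equation}
If $p=2$, then $\sigma^2$ and $\alpha$ are finite, and
\begin{equation}\label{expansion}
H(\mu^n)=nh+\frac12\log\frac{2\pi\e\,\sigma^2n}{d^2}+\alpha+o(1)\,.
\end{equation}
\end{Theorem}

\begin{Remark}
If $G$ is finitely generated, \eqref{Mp} is weaker than a moment of order $p$ for the word length $|\cdot|$. Indeed, $\sum_g\e^{-a|g|}<\infty$ for large $a$, and then $\p(-\log\mu(g_1)>a|g_1|+t)\le C\e^{-t}$.
\end{Remark}

Proposition \ref{sharp} below shows that the coefficient $1/p$ in \eqref{twosided} cannot be lowered. In particular, no $p<2$ suffices for \eqref{expansion}.

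\section{Applications}

\subsection{Entropy increments and the Gromov boundary}

Theorem \ref{T2} applies to non-elementary hyperbolic and relatively hyperbolic groups, to mapping class groups of closed surfaces of genus at least one, and to ${\rm Out}(F_k)$ for $k\ge2$ (see \cite{Os}). By \cite{CFFT}, the Poisson boundary is realized by the limit point $\zeta$ of the walk in the Gromov boundary of ${\mathcal X}$. Hence $H(X_n\,|\,\zeta)=\Delta_n$, and the bound $o(n)$ obtained there improves to $\log n+C$ for every generating measure of finite entropy.

The increments $H(\mu^{n+1})-H(\mu^n)$ decrease to $h$ (see \cite{KV}). The speed of this convergence turns out to depend neither on the group nor on the measure.

\begin{Corollary}
Under the assumptions of Theorem \ref{T2} with $p=2$,
\[
H(\mu^{n+1})-H(\mu^n)=h+\frac{1+o(1)}{2n}\,.
\]
\end{Corollary}

\noindent{\bf Proof.} By concavity, $([tn]-n)(\Delta_{n+1}-\Delta_n)\ge\Delta_{[tn]}-\Delta_n$ for every $t>0$. By \eqref{expansion}, the right-hand side tends to $\frac12\log t$. It remains to let $t$ tend to $1$ from both sides. \hfill$\square$

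\subsection{A local limit theorem along typical trajectories}

The next result gives a second interpretation of $\alpha$ and $\sigma^2$. Its first assertion refines, for the walks considered here, the theorem of \cite{BHM}.

\begin{Corollary}\label{LLT}
Under the assumptions of Theorem \ref{T2} with $p=2$,
\[
\E\big(-\log\G(X_n)\big)=nh+\alpha+o(1)\,.
\]
Moreover, if $Z$ is a standard Gaussian variable,
\[
\sqrt n\ \frac{\mu^n(X_n)}{\G(X_n)}\ \longrightarrow\ \frac{d}{\sigma\sqrt{2\pi}}\,\e^{-Z^2/2}\quad\text{in distribution.}
\]
\end{Corollary}

The proof is given in the Appendix (Section \ref{secLLT}).

\subsection{Subordinated walks}

\begin{Proposition}\label{sharp}
Let $G$ be a countable acylindrically hyperbolic group and let $p\in[1,2]$. There is a generating measure $\mu$ on $G$ which satisfies \eqref{Mp} and for which $\Delta_n/\log n\to1/p$.
\end{Proposition}

\noindent{\bf Proof.} Enumerate $G=\{x_1,x_2,\dots\}$ and let $\mu_0(x_i)=2^{-i}$. Let $(X^0_n)$ be the $\mu_0$-walk, with increments $g_i^0$, Avez entropy $h_0$ and remainder $\Delta^0_n$. Let $N$ be a clock such that $\pi_k=\p(N=k)$ is proportional to $k^{-1-p}(\log(k+1))^{-2}$ for $k\ge1$. Then $N\in{\mathbb L}^p$. Set $m=\E (N)$ and $\mu=\sum_k\pi_k\mu_0^k$. Condition \eqref{Mp} follows from
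\[
-\log\mu(X^0_N)\le-\log\pi_N-\sum_{i\le N}\log\mu_0(g_i^0)\,.
\]

The measure $\mu^n$ is the law of $X^0_{T_n}$, where $T_n$ is a sum of $n$ independent copies of $N$. Items (i) and (iii) of Lemma \ref{clock} below, applied to $\mu_0$, give
\[
-C\le H(\mu^n)-nmh_0-H(T_n)\le\E(\Delta^0_{T_n})\,.
\]
Both $H(T_n)$ and $\E(\Delta^0_{T_n})$ are $O(\log n)$, by \eqref{maxent} and \eqref{twosided}. Hence $h=mh_0$, which is also a case of a theorem of Forghani \cite{Fo}, and $\Delta_n\ge H(T_n)-C$.

Let $\gamma>p$. For $|t|\le\pi$,
\[
1-|\E(\e^{itN})|^2\ge\pi_1\sum_{k\ge1}\pi_{k+1}(1-\cos kt)\ge c|t|^\gamma\,.
\]
To get the last inequality, keep the terms $1/|t|\le k\le2/|t|$ when $t$ is small, and the term $k=1$ otherwise. By Fourier inversion, $\max_j\p(T_n=j)\ll n^{-1/\gamma}$, so that $H(T_n)\ge\gamma^{-1}\log n-C$. We conclude by letting $\gamma$ decrease to $p$ and using \eqref{twosided}. \hfill$\square$

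\section{Proofs of Theorems \ref{T1} and \ref{T2}}

\noindent{\it Facts from boundary theory.} Let $(B,\nu)$ be the Poisson boundary, let $\xi\in B$ be the boundary point of the trajectory, and let $K(x,\cdot)=d(x\nu)/d\nu$. Let $\theta$ be the shift on the increments. We use the following classical facts, valid when $H(\mu)<\infty$ (see \cite{De,KV,Ka}).
\begin{itemize}
\item We have $\xi=X_n\cdot(\xi\circ\theta^n)$. In particular, given $g_1,\dots,g_n$, the law of $\xi$ is $X_n\nu$.
\item Up to null sets, $\xi$ generates the tail $\sigma$-algebra of $(X_n)$.
\item The variables $S_n=\log K(X_n,\xi)$ are integrable, $S_{n+m}=S_n+S_m\circ\theta^n$, and $\E (S_1)=h$. Thus the mutual information ${\rm I}(g_1;\xi)$ equals $h$.
\end{itemize}
For a clock $N$, let $\mu_N$ be the law of $X_N$. Then $\p(X_N=x\,|\,\xi)=\mu_N(x)K(x,\xi)$. Define
\begin{equation}\label{defD}
D_N=-\log\mu_N(X_N)-S_N\ge0\,,\quad\text{so that}\quad \E (D_N)=H(X_N\,|\,\xi)=H(X_N)-h\,\E (N)\,.
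\end{equation}
All these entropies are finite, since $H(N)<\infty$ and $H(X_N)\le H(N)+H(\mu)\E (N)$.

\medskip

\noindent{\it Facts from information theory} (see \cite{CT}). An integer-valued variable $T$ satisfies
\begin{equation}\label{maxent}
H(T)\le\frac12\log\Big(2\pi\e\Big(\Var (T)+\frac1{12}\Big)\Big)\quad\text{and}\quad H(T)\le\log(1+\E|T|)+2\,.
\end{equation}
Let $H_2$ be the binary entropy function. If $T$ takes at most $k$ values and coincides with a function of $Y$ with probability $1-\varepsilon$, Fano's inequality states that $H(T\,|\,Y)\le H_2(\varepsilon)+\varepsilon\log k$.

\medskip

\noindent{\it A decomposition of the remainder.} For a clock $N$, let
\[
a(N)=H(X_N\,|\,\xi)-H(N)\,,\qquad b(N)=H(N\,|\,X_N)\,,\qquad v(N)=\E\big(\Var(N\,|\,X_N)\big)\,.
\]

\begin{Lemma}\label{clock}
Under the assumptions of Theorem \ref{T1}, the following properties hold for every clock $N$.
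\begin{itemize}
\item[(i)] $\E(\Delta_N)=a(N)+b(N)$.
\item[(ii)] $a(N+1)\ge a(N)$. In particular, $\Delta_n=a(n)$ is non-decreasing.
\item[(iii)] $a(N)\ge-\log(2\G(\id))$.
\item[(iv)] If the clocks $N,N'$ take values in $\{0,\dots,m\}$ and their laws are at total variation distance $\varepsilon$, then $|b(N)-b(N')|\le H_2(\varepsilon)+\varepsilon\log(m+1)$.
\end{itemize}
\end{Lemma}

\noindent{\bf Proof.} Item (i) follows from \eqref{defD} and from the identity $H(X_N|N)=H(X_N)+H(N|X_N)-H(N)$.

For (ii), note that $H(X_{N+1}|g_1)=H(X_N)$, and that $g_1$ and $\xi$ are conditionally independent given $X_{N+1}$. Hence
\[
H(X_{N+1})-H(X_N)={\rm I}(g_1;X_{N+1})\ge{\rm I}(g_1;\xi)=h\,.
\]

For (iii), let ${\bf X}$ be the whole trajectory. Then
\[
H(X_N|\xi)\ge H(X_N|{\bf X})=H(N)-H(N|{\bf X},X_N)\ge H(N)-\E\big(\log\#\{k:X_k=X_N\}\big)\,.
\]
For each $n$, $\E(\#\{k:X_k=X_n\})=\sum_{k\ge0}\mu^{|k-n|}(\id)\le2\G(\id)$. Jensen's inequality gives the result.

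For (iv), couple $N$ and $N'$, independently of the walk, so that $J={\bf 1}_{N\ne N'}$ has mean $\varepsilon$. On $\{J=0\}$ the pairs $(N,X_N)$ and $(N',X_{N'})$ agree. Therefore
\[
b(N)\le H(J)+H(N|X_N,J)\le H_2(\varepsilon)+\varepsilon\log(m+1)+H(N'|X_{N'},J)\,,
\]
and the last term is at most $b(N')$. \hfill$\square$

\subsection{Proof of Theorem \ref{T1}}

Let $w_n$ be the smallest power of $2$ such that $w_n\ge n^{3/4}$, and let $V_n=n+U_{w_n}$. If $(u_n)$ is non-decreasing and $n'=n-w_n$, then $\E (u_{V_{n'}})\le u_n\le\E (u_{V_n})$ for large $n$. Hence, for such a sequence and any $l\in(-\infty,+\infty]$,
\begin{equation}\label{sandwich}
\E (u_{V_n})-\tfrac12\log n\to l\quad\Longrightarrow\quad u_n-\tfrac12\log n\to l\,.
\end{equation}
We shall prove that
\begin{equation}\label{limb}
\sigma^2>0\quad\text{and}\quad b(V_n)-\frac12\log n\to\frac12\log\frac{2\pi\e\,\sigma^2}{d^2}\,,
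\end{equation}
including when $\sigma^2=\infty$, and that
\begin{equation}\label{lima}
\text{if }\sigma^2<\infty,\text{ then }\alpha\text{ exists and }a(V_n)\to\alpha\,.
\end{equation}
The theorem follows from these two statements, from items (i)--(iii) of Lemma \ref{clock}, and from \eqref{sandwich} with $u_n=\Delta_n$.

\medskip

We start with the lower bound in \eqref{limb}. Conditioning so as to be left with independent, non-identically distributed summands is a familiar device in the Gaussian approximation of dependent sequences (see Berkes-Liu-Wu \cite{BLW}). Here the summands will be durations.

Choose $n_0\ge1$ such that $\mu^{n_0}(\id)>0$ and $\mu^{n_0+d}(\id)>0$. Call a bounded clock \emph{regular} if it charges both $n_0$ and $n_0+d$. For a regular clock $N$, the conditional law of $N$ given $X_N=\id$ charges these two points. Thus $v(N)>0$, and $\sigma^2>0$.

Let $N$ be any bounded clock, and let $N'$ be obtained by replacing $N$, with probability $\varepsilon$, by a uniform variable on $\{n_0,n_0+d\}$. Conditioning also on whether the replacement took place, we see that $v(N')\ge(1-\varepsilon)v(N)$. The supremum in \eqref{defsigma} may therefore be restricted to regular clocks.

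Let $(N_i)_{i\ge1}$ be iid copies of a regular clock, independent of the walk. Set $m=\E (N_1)$ and
\[
T_0=0\,,\qquad T_k=N_1+\dots+N_k\,,\qquad Y_i=X_{T_{i-1}}^{-1}X_{T_i}\,.
\]
The pairs $(N_i,Y_i)$ are iid, with the law of $(N_1,X_{N_1})$. Take $k=[n/m]$ and $N=T_k+U$, where $U$ is an independent copy of $U_{w_n}$. Then $X_N=Y_1\cdots Y_kY'$, where $(U,Y')$ is independent of the first $k$ pairs. By Lemma \ref{condLLT} of the Appendix,
\[
b(N)\ge H(N\,|\,Y_1,\dots,Y_k,U,Y')=H(T_k\,|\,Y_1,\dots,Y_k)\ge\frac12\log\frac{2\pi\e\,v(N_1)\,n}{m\,d^2}-o(1)\,.
\]
The total variation distance between the laws of $N$ and $V_n$ is at most $\E|T_k-n|/w_n\ll n^{-1/4}$, and both clocks are bounded by $Cn$. Hence $b(V_n)=b(N)+o(1)$, by Lemma \ref{clock} (iv). Taking the supremum over regular clocks gives the lower bound in \eqref{limb}. This proves \eqref{limb} when $\sigma^2=\infty$.

\medskip

From now on, $\sigma^2<\infty$. Given $X_{V_n}$, the clock $V_n$ lies in one class modulo $d$. By \eqref{maxent} and Jensen's inequality,
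\[
b(V_n)\le\frac12\log\Big(2\pi\e\Big(\frac{v(V_n)}{d^2}+\frac1{12}\Big)\Big)\,.
\]
Since $v(V_n)\le\sigma^2(n+w_n)$, this completes the proof of \eqref{limb}.

\medskip

We turn to \eqref{lima}. Let $w\ge1$ and $1\le k\le2\sqrt w$ be integers. Write $N=U_{kw}$ as $N=wJ+U$, where $J$ and $U$ are independent and uniform on $\{0,\dots,k-1\}$ and $\{0,\dots,w-1\}$. From $H(X_N|J)=H(X_N)+H(J|X_N)-\log k$ and \eqref{defD}, we get
\[
\frac1k\sum_{j<k}a(jw+U_w)=a(U_{kw})+H(J|X_N)\,.
\]
Let $\widehat N=\E(N|X_N)$ and $r=\lceil w^{5/6}\rceil$. If $r\le U\le w-1-r$ and $|N-\widehat N|\le r$, then $J=[\widehat N/w]$. By \eqref{defsigma} and Chebyshev's inequality,
\[
\p\big(J\ne[\widehat N/w]\big)\le\frac{2r}{w}+\frac{\sigma^2kw}{r^2}\le Cw^{-1/6}\,.
\]
Fano's inequality now gives
\begin{equation}\label{average}
\frac1k\sum_{j<k}a(jw+U_w)\le a(U_{kw})+Cw^{-1/7}\,.
\end{equation}

Take first $k=2$. By Lemma \ref{clock} (ii), $a(U_{2w})\ge a(U_w)-Cw^{-1/7}$. The errors are summable along the powers of $2$, so $a(U_{2^i})$ has a limit in $(-\infty,+\infty]$. By \eqref{defD}, this limit is $\alpha$.

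Take next $w=w_n$, and let $k$ be a power of $2$ in $[\sqrt w,2\sqrt w]$. The proportion $\varepsilon_n$ of indices $j<k$ such that $jw<n$ is $O(n^{-1/8})$. By \eqref{average} and Lemma \ref{clock} (ii)--(iii),
\[
a(U_w)\le a(V_n)\quad\text{and}\quad(1-\varepsilon_n)\,a(V_n)\le a(U_{kw})+o(1)\,.
\]
Both $w$ and $kw$ are powers of $2$, so $a(V_n)\to\alpha$. This proves \eqref{lima} and the theorem. \hfill$\square$

\subsection{Proof of Theorem \ref{T2}}

By Theorem \ref{T1}, only the upper bound in \eqref{twosided} needs a proof. All the geometry is contained in the following estimate, which we prove in Section \ref{secgeo}.

\begin{Proposition}\label{geo}
Under the assumptions of Theorem \ref{T2}, there is a constant $C$ such that, for every $n\ge1$ and every clock $N\le n$,
\[
\|D_N\|_p\le\log n+C\,.
\]
\end{Proposition}

Let $N=n+U_n$. By Proposition \ref{geo}, $a(N)=\E (D_N)-\log n\le C$. By Lemma \ref{clock},
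\begin{equation}\label{reduc}
\Delta_n\le\E(\Delta_N)\le b(N)+C\,.
\end{equation}
Since $b(N)\le\log n$, this settles the case $p=1$.

Let now $p\in(1,2]$. We claim that
\begin{equation}\label{momentS}
\|S_n-nh\|_p\ll n^{1/p}\,.
\end{equation}
We use a dyadic decomposition, as Mathieu-Sisto \cite{MS} do for defective cocycles. Let $I_n=-\log\mu^n(X_n)=S_n+D_n$. Since $S_n$ is additive,
\[
\Gamma_j:=I_{2^j}+I_{2^j}\circ\theta^{2^j}-I_{2^{j+1}}=D_{2^j}+D_{2^j}\circ\theta^{2^j}-D_{2^{j+1}}\,.
\]
The first expression shows that $\Gamma_j$ depends only on $g_1,\dots,g_{2^{j+1}}$. The second one and Proposition \ref{geo} show that $\|\Gamma_j\|_p\ll j+1$. Now
\[
I_{2^k}=\sum_{i=0}^{2^k-1}I_1\circ\theta^i-\sum_{j=0}^{k-1}\ \sum_{i=0}^{2^{k-j-1}-1}\Gamma_j\circ\theta^{i2^{j+1}}\,,
\]
and each sum over $i$ has iid terms. The von Bahr-Esseen inequality \cite{BE} states that $\E|\sum_i Z_i|^p\le2\sum_i\E|Z_i|^p$ for independent centered variables. It gives
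\[
\|I_{2^k}-\E (I_{2^k})\|_p\ll2^{k/p}+\sum_{j<k}(j+1)2^{(k-j)/p}\ll2^{k/p}\,.
\]
Since $\|D_{2^k}\|_p\ll k+1$, the bound \eqref{momentS} holds for $n=2^k$. By additivity, stationarity and the binary expansion of $n$, it holds for all $n$.

Given $(N,X_N)$, the law of $\xi$ is $X_N\nu$, so that $b(N)=H(N|X_N,\xi)$. Moreover, $S_N$ is a function of $(X_N,\xi)$, and $h>0$. By \eqref{maxent} and \eqref{momentS},
\[
b(N)\le H\big(N-[S_N/h]\big)\le\frac1p\log n+C\,.
\]
Together with \eqref{reduc}, this proves the theorem. \hfill$\square$

\subsection{Proof of Proposition \ref{geo}}\label{secgeo}

Fix a non-elementary acylindrical action on a hyperbolic space $({\mathcal X},\rho)$, and a point $o\in{\mathcal X}$. For $x,y,z\in G$, write $\rho(x,y)=\rho(xo,yo)$, $|x|=\rho(\id,x)$, and
\[
(x|y)_z=\tfrac12\big(\rho(x,z)+\rho(y,z)-\rho(x,y)\big)\,,\qquad (x|y)=(x|y)_{\id}\,.
\]
We have $(x|y)_z+(z|y)_x=\rho(x,z)$ and $(x|y)\le(x|y)_z+|z|$. Hyperbolicity provides $\delta\ge0$ such that $(x|y)_u\ge\min\{(x|z)_u,(z|y)_u\}-\delta$ for all $x,y,z,u$.

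We use the existence of Schottky sets, in the following form (Gou\"ezel \cite[Corollary 3.13]{Go22}). There is $\kappa>0$ such that, for every $\Lambda>0$, one can find $\ell\ge1$ and a non-empty finite set $\Sc$ in the support of $\mu^\ell$ with $|s|\ge\Lambda$ for all $s\in\Sc$, and such that, for every $z\in G$,
\begin{equation}\label{Schottky}
\#\{s\in\Sc:(z|s)>\kappa\}\le\frac{\#\Sc}{48}\,,\qquad\#\{s\in\Sc:(z|s^{-1})>\kappa\}\le\frac{\#\Sc}{48}\,.
\end{equation}
Set $r=\kappa+2\delta+1$ and $\varepsilon=2r+4\kappa+4\delta$, and let $R_0,m_0$ be given by \eqref{acyl}. Choose $\Lambda=\max(R_0,r+3\kappa+\delta)$, and then $\ell$ and $\Sc$. Let $\beta\in(0,1)$ be such that $\mu^\ell$ dominates $\beta$ times the uniform law on $\Sc$.

Fix $n\ge1$ and $M\ge n+\ell$, and let $\lambda=\mu^M$. We first condition on $X_M$ instead of $\xi$. No constant below depends on $n$ or $M$.

\medskip

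\noindent{\it Step 1: light directions.} The following is an analogue of the distinction between heavy and light edges in a weighted tree \cite{ST}. For $x\in G$ and $s\in\Sc$, define the shadows
\[
A_x=\{z\in G:(x|z)\ge|x|-\kappa-\delta\}\,,\qquad A_{x,s}=\{z\in G:(xs|z)\ge|x|+\kappa+1\}\,.
\]
Say that $(x,s)$ is \emph{straight} if $(\id|xs)_x\le\kappa$, that is, if $(x^{-1}|s)\le\kappa$. In that case $(x|xs)\ge|x|-\kappa$, so $A_{x,s}\subset A_x$ by hyperbolicity. Say that $(x,s)$ is \emph{light} if it is straight and $\lambda(A_{x,s})\le\lambda(A_x)/2$.

If $z\in A_{x,s}$, then $(s|x^{-1}z)=(xs|z)_x>\kappa$. By \eqref{Schottky}, a given $z$ thus belongs to at most $\#\Sc/48$ of the sets $A_{x,s}$. Hence the sum of $\lambda(A_{x,s})$ over the straight pairs is at most $\lambda(A_x)\#\Sc/48$, and at most $2\#\Sc/48$ straight pairs fail to be light. At most $\#\Sc/48$ pairs are not straight. So, for every $x\in G$,
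\begin{equation}\label{light}
\#\{s\in\Sc:(x,s)\text{ is not light}\}\le\#\Sc/16\,.
\end{equation}

\noindent{\it Step 2: markers and their heights.} Let $y$ be in the support of $\lambda$. Say that $(x,s)$ \emph{points to} $y$ if $(x|y)_{xs}\le\kappa$, that is, if $(s^{-1}|(xs)^{-1}y)\le\kappa$.

Suppose that $(x,s)$ is straight and points to $y$. Then $(x|\id)_{xs}\ge\Lambda-\kappa>\kappa+\delta$, and hyperbolicity forces $(\id|y)_{xs}\le\kappa+\delta$. Since $|xs|\ge|x|+\Lambda-2\kappa$, we obtain
\begin{equation}\label{aligned}
(xs|y)\ge|xs|-\kappa-\delta\ge|x|+r\,,\quad\text{and in particular}\quad y\in A_{x,s}\subset A_x\,.
\end{equation}
Using hyperbolicity again,
\begin{equation}\label{incl}
\{z:(y|z)\ge|x|+r\}\subset A_{x,s}\quad\text{and}\quad A_x\subset\{z:(y|z)\ge|x|-r\}\,.
\end{equation}

Call $x$ a \emph{$y$-marker}, with witness $s$, if $(x,s)$ is light and points to $y$. Consider the non-negative, non-decreasing function
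\[
F_y(t)=-\log\lambda\{z:(y|z)\ge t\}\,,
\]
and define the \emph{height} of a $y$-marker $x$ as $u_y(x)=F_y(|x|-r)$. It is finite because $y\in A_x$. By \eqref{incl} and lightness,
\begin{equation}\label{jump}
u_y(x)\le-\log\lambda(A_x)\quad\text{and}\quad F_y(|x|+r)\ge u_y(x)+\log2\,.
\end{equation}

Let $x,x'$ be $y$-markers with the same witness $s$, whose heights differ by less than $\log 2$. By \eqref{jump} and the monotonicity of $F_y$, we have $\big||x|-|x'|\big|<2r$. By straightness, $\big||xs|-|x's|\big|\le2r+2\kappa$. By \eqref{aligned} and hyperbolicity,
\[
(x|x')\ge\min(|x|,|x'|)-\kappa-2\delta\,,\qquad(xs|x's)\ge\min(|xs|,|x's|)-\kappa-2\delta\,.
\]
It follows that $\rho(x,x')\le\varepsilon$ and $\rho(xs,x's)\le\varepsilon$. In other words, $x^{-1}x'$ moves each of the points $o$ and $so$ by at most $\varepsilon$. By \eqref{acyl}, for every integer $i\ge0$,
\begin{equation}\label{count}
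\#\big\{y\text{-markers }x:\ i\log2\le u_y(x)<(i+1)\log2\big\}\le m_0\,\#\Sc\,.
\end{equation}

\noindent{\it Step 3: the markers visited by the walk.} Let $\iota_i=-\log\mu(g_i)$ and $\Sigma_t=\iota_1+\dots+\iota_t$.

Let $t\le n$. For any values of $x=X_t$ and of $z=X_{t+\ell}^{-1}X_M$, \eqref{Schottky} shows that $(x,s)$ is straight and points to $xsz$ for at least half of the elements $s\in\Sc$. By \eqref{aligned}, $xsz\in A_x$ for these $s$. Hence $\lambda(A_x)\ge\beta\mu^t(x)/2$. Since $\mu^t(X_t)\ge\e^{-\Sigma_t}$, \eqref{jump} shows that
\begin{equation}\label{height}
u_{X_M}(X_t)\le\Sigma_n+\log(2/\beta)\quad\text{whenever $t\le n$ and $X_t$ is an $X_M$-marker.}
\end{equation}

We next claim that, for $0\le t\le j\le n$ and $k=[(j-t)/\ell]$,
\begin{equation}\label{gap}
\p\big(\text{none of }X_t,\dots,X_j\text{ is an $X_M$-marker}\ \big|\ g_1,\dots,g_t\big)\le2(1-\beta/2)^k\,.
\end{equation}
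Let $t_i=t+i\ell$ and $s_i=X_{t_i}^{-1}X_{t_{i+1}}$ for $0\le i<k$. The $s_i$ are iid with law $\mu^\ell$. We may generate them by selecting each index independently with probability $\beta$, and drawing $s_i$ uniformly in $\Sc$ when $i$ is selected, and from the residual law otherwise. Condition on the selected indices, and let $k'$ be their number.

Fix a set of $q$ selected indices. Reveal the $s_i$ in increasing order. By \eqref{light}, the probability that $(X_{t_i},s_i)$ fails to be light at all these $q$ indices is at most $16^{-q}$. Alternatively, reveal $X_{t_k}^{-1}X_M$ and then the $s_i$ in decreasing order. Whether $(X_{t_i},s_i)$ points to $X_M$ depends only on $s_i$ and $X_{t_{i+1}}^{-1}X_M$. By \eqref{Schottky}, the probability that this fails at all the $q$ indices is also at most $16^{-q}$.

If there is no marker, one of the two kinds of failure occurs at $k'/2$ selected indices or more. This has probability at most $2\cdot2^{k'}16^{-k'/2}=2\cdot2^{-k'}$. Since $\E(2^{-k'})=(1-\beta/2)^k$, the claim \eqref{gap} follows.

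\medskip

\noindent{\it Step 4: comparison with a measure of bounded mass.} Define two measures on $G$ by
\[
q_y=\delta_{\id}+\frac1n\sum_{x\ y\text{-marker}}\e^{-u_y(x)/n}\,\delta_x\,,\qquad Q_y=q_y*\sum_{k\ge0}2^{-k}\mu^k\,,
\]
where $\delta_x$ is the Dirac mass at $x$. By \eqref{count}, $Q_y(G)\le C$ for all $y$.

Fix $j\le n$. Let $\tau$ be the last time $t\le j$ at which $X_t$ is an $X_M$-marker, with $\tau=0$ if there is no such time. Then
\[
Q_{X_M}(X_j)\ge q_{X_M}(X_\tau)\prod_{t=\tau+1}^j\frac{\mu(g_t)}2\,.
\]
By \eqref{height}, $-\log Q_{X_M}(X_j)\le\log n+Z_j$, where
\[
Z_j=\frac{\Sigma_n+\log(2/\beta)}n+\sum_{t=1}^j(\iota_t+\log2){\bf 1}_{\tau<t}\,.
\]
The first term is bounded in ${\mathbb L}^p$ by \eqref{Mp}. Since $\iota_t$ is a function of $g_t$, \eqref{gap} gives $\|(\iota_t+\log2){\bf 1}_{\tau<t}\|_p\le C\e^{-c(j-t)}$. Hence $\|Z_j\|_p\le C$ for all $j\le n$.

Let now $N\le n$ be a clock, and let $P_y(x)=\p(X_N=x\,|\,X_M=y)$. We have
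\[
\E\Big(\frac{Q_{X_M}(X_N)}{P_{X_M}(X_N)}\Big)\le\sup_yQ_y(G)\le C\,.
\]
The positive part $Z'$ of the logarithm of this ratio is therefore bounded in ${\mathbb L}^p$. Since $0\le-\log P_{X_M}(X_N)\le\log n+Z_N+Z'$, we obtain
\[
\|\log P_{X_M}(X_N)\|_p\le\log n+C\,.
\]
By the Markov property, $P_{X_M}(x)=\p(X_N=x\,|\,X_M,X_{M+1},\dots)$. As $M\to\infty$, this reverse martingale converges almost surely to $\p(X_N=x\,|\,\xi)$, for every $x$. Thus $-\log P_{X_M}(X_N)\to D_N$ almost surely, and Fatou's lemma ends the proof. \hfill$\square$

\section{Appendix}

\subsection{A conditional local limit estimate}

The following lemma is obtained by the classical Fourier proof of Gnedenko's local limit theorem. For the entropy of sums of iid lattice variables, see \cite{GK}.

\begin{Lemma}\label{condLLT}
Let $(N_i,Y_i)_{i\ge1}$ be iid, with $N_1$ bounded and integer-valued, and $Y_1$ discrete. Assume that the law of $N_1$ given $Y_1=y$ is carried by one class modulo $d$ for every $y$, and that it charges two integers at distance $d$ for some $y_0$ with $\p(Y_1=y_0)>0$. Let $v=\E(\Var(N_1|Y_1))$ and $T_k=N_1+\dots+N_k$. Then
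\[
\liminf_{k\to\infty}\Big(H(T_k\,|\,Y_1,\dots,Y_k)-\frac12\log k\Big)\ge\frac12\log\frac{2\pi\e\,v}{d^2}\,.
\]
\end{Lemma}

\noindent{\bf Proof.} Subtracting a function of $Y_i$ from $N_i$ and dividing by $d$, we may assume that $d=1$. Given the $Y_i$, the $N_i$ are independent. Let $P_k$ and $m_k$ be the conditional law and mean of $T_k$, let $\psi_k$ be the conditional characteristic function of $T_k-m_k$, and let $s_k=\sqrt{kv}$.

Let $E_k$ be the event that at least $k\p(Y_1=y_0)/2$ of $Y_1,\dots,Y_k$ are equal to $y_0$. Then $\p(E_k^c)\ll1/k$, and almost surely $E_k$ holds for all large $k$. On $E_k$, we have $|\psi_k(t)|\le\e^{-ckt^2}$ for $|t|\le\pi$. By Fourier inversion, $s_kP_k\le C_1$ on $E_k$, for some constant $C_1\ge1$.

By the strong law of large numbers for the conditional variances and the boundedness of the $N_i$, almost surely $\psi_k(t/s_k)\to\e^{-t^2/2}$ for all $t$. Let $\varphi$ be the standard Gaussian density. Fourier inversion and dominated convergence give
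\[
\sup_j\big|s_kP_k(j)-\varphi((j-m_k)/s_k)\big|\to0\quad\text{a.s.}
\]
On $E_k$, all the terms of the sum
\[
H(P_k)-\log s_k+\log C_1=\sum_jP_k(j)\log\frac{C_1}{s_kP_k(j)}
\]
are non-negative. Keep those with $|j-m_k|\le Rs_k$, and let $k$ and then $R$ tend to infinity. We find that the lower limit of the sum is almost surely at least $\int\varphi\log(C_1/\varphi)=\log C_1+\frac12\log(2\pi\e)$. We conclude by applying Fatou's lemma on $E_k$, and by using $H(P_k)\ge0$ and $\p(E_k^c)\log s_k\to0$ on the complement. \hfill$\square$

\subsection{Proof of Corollary \ref{LLT}}\label{secLLT}

We shall use the following fact twice: if $\E(\e^{Y_n})\le1+o(1)$ and $\E (Y_n)\ge-o(1)$, then
\begin{equation}\label{elem}
Y_n\to0\text{ in probability}\quad\text{and}\quad \e^{Y_n}\to1\text{ in }{\mathbb L}^1\,.
\end{equation}
Indeed, the non-negative variables $\e^{Y_n}-1-Y_n$ have means tending to $0$. This gives the first assertion, and the second one follows from Scheff\'e's lemma.

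Let $R_j=\log(\G(X_j)/\mu^j(X_j))$. It is non-negative, and it is integrable because $\G\le\G(\id)$. Write $V=V_n$, $w=w_n$, $W=\{n,\dots,n+w-1\}$, and $\G_A=\sum_{j\in A}\mu^j$ for a set $A$ of integers. The conditional law of $V$ given $X_V=x$ is $P_x(j)={\bf 1}_W(j)\mu^j(x)/\G_W(x)$. We first show that
\begin{equation}\label{window}
\E\big|R_V+\log P_{X_V}(V)\big|=\E\Big(\log\frac{\G(X_V)}{\G_W(X_V)}\Big)\to0\,.
\end{equation}

Let $L=\lceil n^{11/10}\rceil$, $N=U_L$ and $J={\bf 1}_W(N)$, with $n$ so large that $n+w\le L$. We guess $J$ from $X_N$ by testing whether $\widehat N=\E(N|X_N)$ lies in $[n,n+w)$. An error requires that $N$ be within $L^{2/3}$ of $n$ or $n+w$, or that $|N-\widehat N|>L^{2/3}$. Since $\sigma^2<\infty$, this has probability $O(L^{-1/3})$. By Fano's inequality,
\[
\frac wL\,\E\Big(\log\frac{\G_{[0,L)}(X_V)}{\G_W(X_V)}\Big)\le H(J|X_N)\ll L^{-1/3}\log L\,.
\]
The expectation on the left thus tends to $0$, because $L^{2/3}\log L=o(w)$.

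As $G$ is non-amenable, convolution by $\mu$ has spectral radius less than $1$ on $\ell^2(G)$ (see \cite{DG}). Hence $\G-\G_{[0,L)}\le C\e^{-cL}$. For $j\in W$ we have $\G_{[0,L)}(X_j)\ge\e^{-\Sigma_j}$, where $\Sigma_j=-\sum_{i\le j}\log\mu(g_i)$. Therefore
\[
\E\Big(\log\frac{\G(X_j)}{\G_{[0,L)}(X_j)}\Big)\le\log(1+C\e^{-cL/2})+\E\big((\Sigma_j-cL/2)^+\big)\ll\frac nL\,,
\]
since the mean and the variance of $\Sigma_j$ are $O(n)$. This proves \eqref{window}.

\medskip

We next identify $P_x$. Let $m(x)=\E(V|X_V=x)$. On the class modulo $d$ which carries $P_x$, define
\[
\varphi_x(j)=\frac d{\sigma\sqrt{2\pi n}}\exp\Big(-\frac{(j-m(x))^2}{2\sigma^2n}\Big)\,.
\]
Its total mass is $1+o(1)$, uniformly in $x$. The variable $Y_n=\log(\varphi_{X_V}(V)/P_{X_V}(V))$ therefore satisfies $\E(\e^{Y_n})\le1+o(1)$. By \eqref{limb} and \eqref{defsigma},
\[
\E (Y_n)=b(V)-\frac12\log\frac{2\pi\sigma^2n}{d^2}-\frac{v(V)}{2\sigma^2n}\ge-o(1)\,.
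\]
By \eqref{elem}, $Y_n\to0$ in probability and $\E\big(\sum_j|P_{X_V}(j)-\varphi_{X_V}(j)|\big)\to0$. In particular, $(V-m(X_V))/(\sigma\sqrt n)$ converges in distribution to $Z$. With \eqref{window}, this gives
\begin{equation}\label{limRV}
R_V-\frac12\log\frac{2\pi\sigma^2n}{d^2}\to\frac{Z^2}2\quad\text{in distribution.}
\end{equation}

It remains to replace $V$ by $n$. For $j\ge n$, we have $\G*\mu^{j-n}\le\G$, so that
\[
\E\big(\e^{R_n-R_j}\big)\le\sum_y(\G*\mu^{j-n})(y)\,\frac{\mu^j(y)}{\G(y)}\le1\,.
\]
By Jensen's inequality, $\E (R_n)$ is non-decreasing. By \eqref{window}, $\E (R_V)=b(V)+o(1)$. Hence \eqref{limb} and \eqref{sandwich} give
\begin{equation}\label{meanR}
\E (R_n)=\frac12\log\frac{2\pi\e\,\sigma^2n}{d^2}+o(1)=\E (R_V)+o(1)\,.
\end{equation}
We may thus apply \eqref{elem} to $R_n-R_V$, and \eqref{limRV} holds with $R_n$ in place of $R_V$. This is the second assertion of the corollary. The first one follows from \eqref{expansion}, \eqref{meanR} and the identity $\E(-\log\G(X_n))=H(\mu^n)-\E (R_n)$. \hfill$\square$

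\end{document}
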